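\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frt}{\mathfrak t}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bc}{\mathbf c}
\newcommand{\al}{\alpha}
\newcommand{\vep}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\hgt}{\operatorname{ht}}
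\newcommand{\udim}{\underline{\dim}\,}

\begin{document}

\centerline{\Large\bf Crystals on Schubert Cells and Pitman's Theorem}
\vskip4pt
\centerline{\Large\bf for Affine Lie Algebras}
\vskip15pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{Abstract}
We prove Pitman's theorem for every affine Kac-Moody algebra. Iterated Pitman transforms are ultra-discretizations of flows on the geometric crystals of Schubert cells. We show that on Brownian paths their increments stabilize as the cells exhaust the affine flag variety, and that the limit is, after time inversion, the Brownian motion conditioned to stay in the alcove.

\section{Introduction}

Many of Kashiwara's crystals come from algebraic varieties. Berenstein and Kazhdan \cite{BK} introduced geometric crystals for reductive groups, and Nakashima \cite{N} extended them to Kac-Moody groups. He showed that the Schubert cell of $w=s_{i_1}\cdots s_{i_n}$ is a geometric crystal whose ultra-discretization is the crystal $B_{i_1}\otimes\cdots\otimes B_{i_n}$ of the Langlands dual algebra. The goal stated in \cite{N} is the affine flag variety itself, and a remark in \cite[Sect.4]{N} explains why the direct limit over $w$ does not reach it. In finite type one simply takes the longest element $w_0$. In affine type one has to find out what survives when $w$ tends to infinity.

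The same passage to the limit is the obstacle in a problem of probability. Pitman \cite{P} proved that if $f$ is a real Brownian motion, then $f(t)-2\min_{u\le t}f(u)$ is a Brownian motion conditioned to stay positive. For a path $\pi$ in the weight space and a simple root $\al_i$, the {\it Pitman transform} is
\begin{equation}\label{pitman}
P_i\pi(t):=\pi(t)-\min_{u\le t}\langle\al_i^\vee,\pi(u)\rangle\,\al_i .
\end{equation}
The composite $P_w=P_{i_n}\cdots P_{i_1}$ is the ultra-discretization of a flow on the Schubert cell of $w$ (see 3.1). Following \cite{OY} and \cite{BJ}, Biane, Bougerol and O'Connell \cite{BBO} proved that, for a finite Coxeter group, $P_{w_0}$ turns Brownian motion into Brownian motion conditioned to stay in the Weyl chamber. Chhaibi \cite{C} lifted this to geometric crystals.

In affine type the level plays the role of time, and the conditioned process was constructed by Defosseux \cite{D1}, \cite{D2}. Bougerol and Defosseux \cite{BD} proved Pitman's theorem for $A_1^{(1)}$. They discovered that the iterated transforms do not converge, but that they do after a correction of the last step. A converse for $A_1^{(1)}$ is due to Defosseux and Herent \cite{DH}. These works use an explicit description of the string coordinates of $A_1^{(1)}$. As far as we know, no other affine type has been treated.

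In this article we treat all affine types, twisted or not. Let $\pi$ be a space-time Brownian motion with drift $\nu$ in the alcove, let $i_1,i_2,\dots$ be any sequence containing each index infinitely often, and put $\pi_n=P_{i_n}\cdots P_{i_1}\pi$. Our main result, Theorem \ref{main}, says that almost surely
\[
Z(t)=\lim_{s\to0}\ \lim_{n\to\infty}\bigl(\pi_n(t)-\pi_n(s)\bigr)
\]
exists and does not depend on the sequence, and that $uZ(1/u)$ is the Brownian motion started at $\nu$ and conditioned to stay in the alcove forever.
\[
\xymatrix@R=16pt@C=75pt{
\{\hbox{Geometric crystal on a cell}\}\ar[r]^-{\rm ultra\hbox{-}discretization}&\{P_w\pi\}\ar[d]^{w\to\infty}\\
\{\hbox{Brownian motion in the alcove}\}&\{Z\}\ar[l]_-{\rm time\ inversion}}
\]
For a sequence which repeats a Coxeter word, the corrected transforms of \cite{BD} converge uniformly to the coordinates of $Z$. Moreover $Z$ is independent of the string coordinates of $\pi$, and $\pi$ can be rebuilt from the two. As an application, the radial part of the Brownian motion on a compact simple Lie group, for instance the eigenvalue process on $SU(n)$, is an explicit functional of a Euclidean Brownian motion.

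The proof needs no description of string cones. We show that the stabilization of the increments is an event invariant under all the $P_i$, and that every such event is independent of the event that $\pi$ is almost dominant. For an almost dominant path, Kashiwara's involution $*$ shows that the transforms do nothing after a short time. Several ingredients are borrowed. The random walk in Sect.4 is that of \cite{LLP}, scaled as in \cite{D1} and \cite{BD}, and time inversion is used as in \cite{D2} and \cite{BD}. The cancellation in Lemma \ref{indep} is a continuous form of the involutions in \cite{GZ} and \cite{Li}.

We work at the ultra-discrete level, and we do not construct a birational structure on the affine flag variety. Nor do we determine the asymptotics of the constant $\pi_n-Z$, which is known for $A_1^{(1)}$ \cite{BD}.

Sect.2 collects facts on affine algebras, crystals and preprojective algebras. Sect.3 proves two deterministic inequalities for Pitman transforms. Sect.4 studies random elements of crystals, and Sect.5 their Brownian limit. The main theorem is proved in Sect.6 and applied in Sect.7.

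\section{Affine Lie algebras and Crystals}

\subsection{Affine weights}
We follow \cite{Kac}. Let $\frg$ be an affine Lie algebra with Cartan matrix $a_{ij}=\langle\al_i^\vee,\al_j\rangle$ $(i,j\in I)$, real weight space $\frt^*$, null root $\delta$ and central element $K=\sum a_i^\vee\al_i^\vee$. Put $\lev(x):=\langle K,x\rangle$ and normalize the invariant form by $(\delta,x)=\lev(x)$. The fundamental weight $\Lambda_0$ has level $1$, and $\rho:=\sum\Lambda_i$ has level $h^\vee$. We write $\hgt(\sum c_i\al_i):=\sum c_i$.

Set $V:=\frt^*/\R\delta$ and let $V_t\subset V$ be the hyperplane of level $t$. Then $V_0$ is a Euclidean space, with norm $\|\cdot\|$. The number $(\beta,x)$ makes sense for $\beta\in\sum\R\al_i$ and $x\in V$. We put
\[
x^i:=\langle\al_i^\vee,x\rangle,\qquad |x|:=\max_i|x^i|,\qquad
\cC:=\{x\in V\,|\,x^i>0\ \forall i\},\qquad \cA:=\cC\cap V_1 ,
\]
and call $\cA$ the {\it alcove}. The Weyl group $W$ contains with finite index the translations $t_\gamma$, where $\gamma$ runs over a lattice $\mathsf M$ of $V_0$:
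\begin{equation}\label{transl}
t_\gamma(x)=x+\lev(x)\gamma-\bigl((x,\gamma)+\tfrac12\|\gamma\|^2\lev(x)\bigr)\delta .
\end{equation}
The letters $C,\kappa$ denote positive constants depending only on $\frg$.

\subsection{Crystals and paths}
We use the following standard facts.

(B1) (\cite{K1}) The crystal $B(\infty)$ has a weight preserving involution $*$. Put $\vep_i^*(b):=\vep_i(b^*)$. For a dominant integral weight $\mu$, the crystal $B(\mu)$ is identified with $\{b\in B(\infty)\,|\,\vep_i^*(b)\le\mu^i\ \forall i\}$, compatibly with $\tilde e_i$ and $\vep_i$. We write $\wt b$ for the weight in $B(\infty)$, so that the weight in $B(\mu)$ is $\mu+\wt b$, and
\begin{equation}\label{phi}
\varphi_i^\mu(b):=\vep_i(b)+(\mu+\wt b)^i\ge0\qquad(b\in B(\mu)).
\end{equation}

(B2) (\cite{Li}, \cite{K2}, \cite{BBO}) The crystal $B(\mu)$ is realized by Lakshmibai-Seshadri paths, among which are the straight paths to the weights $w\mu$. Concatenation realizes the tensor product. For such a concatenation $\eta$ we have $\vep_i(\eta)=-\min\eta^i$ and $\tilde e_i^{\max}\eta=P_i\eta$. Each connected component contains a unique dominant path, and it is isomorphic to $B(\mu')$, where $\mu'$ is the end point of that path.

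For a word $\bi=(i_1,\dots,i_n)$ and an element $b$ of a crystal, set
\[
D_\bi(b):=\wt(\tilde e_{i_n}^{\max}\cdots\tilde e_{i_1}^{\max}b)-\wt(b).
\]
We write $\bi\preceq\bj$ if $\bi$ is a subword of $\bj$, not necessarily a consecutive one.

\subsection{Preprojective algebras}
Suppose that $(a_{ij})$ is symmetric. Let $\Pi$ be the preprojective algebra of its graph, with vertex idempotents $1_i$. It is a finite module over its center, which is the coordinate ring of a Kleinian surface singularity \cite{CH}. As in \cite{BIRS}, set
\[
J_i:=\Pi(1-1_i)\Pi,\qquad J_\bi:=J_{i_n}\cdots J_{i_1}.
\]
Clearly $J_\bj\subset J_\bi$ if $\bi\preceq\bj$. We regard dimension vectors as elements of $\sum\mathbb Z_{\ge0}\al_i$. The next statement is a reformulation of a theorem of Nakajima.

\begin{pro}[\cite{Nj}]\label{nak}
For $b_1\in B(\mu_1)$ and $b_2\in B(\mu_2)$ there is a surjection $M\to M_1$ of finite-dimensional $\Pi$-modules such that, for all words $\bi$,
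\[
D_\bi(b_1\otimes b_2)=\udim M/J_\bi M,\qquad D_\bi(b_1)=\udim M_1/J_\bi M_1 .
\]
\end{pro}
\begin{proof}
By \cite[Sect.4]{Nj}, the irreducible components of the tensor product variety form the crystal $B(\mu_1)\otimes B(\mu_2)$. Take a very general point of the component $b_1\otimes b_2$. It is a framed representation on a graded space $N$. Let $M$ be the quotient of $N$ by the subrepresentation generated by the image of the framing. By the definition of the crystal structure, $\vep_i(b_1\otimes b_2)=\dim M/J_iM$, and the preimage of $J_iM$ in $N$ is a very general point of $\tilde e_i^{\max}(b_1\otimes b_2)$. Iterating, we get the first formula.

By the definition of the variety \cite[Sect.3]{Nj}, $N$ has a quotient $M_1$ which is a very general point of the component $b_1$ of the Lagrangian quiver variety. The framing map into $M_1$ vanishes, so $M_1$ is a quotient of $M$. The second formula follows like the first.
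\end{proof}

\section{Pitman transforms}

\subsection{Pitman transforms and Schubert cells}
A {\it path} is a continuous map $\pi$ from $[0,\infty)$ or $[0,T]$ to $V$ with $\pi(0)=0$ and $\lev\pi(t)=t$.

\begin{df}
For a path $\pi$ and a finite or infinite sequence $i_1,i_2,\dots$, set $\pi_0:=\pi$, $\pi_k:=P_{i_k}\pi_{k-1}$ and
\[
\xi_k(t):=-\min_{u\le t}\pi_{k-1}^{i_k}(u),\qquad y_k(t):=\pi_{k-1}^{i_k}(t)+\xi_k(t)\ge0 .
\]
For $\bi=(i_1,\dots,i_n)$, put $P_\bi\pi:=\pi_n$ and $D_\bi(t):=\sum_{k\le n}\xi_k(t)\al_{i_k}\in\frt^*$. An infinite sequence is {\it admissible} if each index occurs in it infinitely often. It is {\it cyclic} if it repeats a word $\bc$ which contains each index exactly once.
\end{df}

Thus $P_\bi\pi=\pi+D_\bi$ modulo $\delta$. The functions $\xi_k$ are nondecreasing, and $\xi_k$ is constant near any time at which $y_k>0$. They are the {\it string coordinates} of $\pi$.

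Let us indicate the relation with geometric crystals, which goes back to \cite{BBO} and \cite{C} and is not needed in the proofs. Let $\bi$ be reduced, and take the coordinates $c_1,\dots,c_n$ of \cite[Sect.5]{N} on the Schubert cell of the Langlands dual group. By the formula for the action of $x_i(a)$ given there, the vector field $\sum_i\exp(-\pi^i(t))e_i$ has the trajectory
\[
c_k(t)=\int_0^t \exp(-\pi^{i_k}(u))\prod_{j<k}c_j(u)^{-a_{i_ki_j}}\,du .
\]
Its ultra-discretization is $\xi_k(t)=\max_{u\le t}\bigl(-\pi^{i_k}(u)-\sum_{j<k}a_{i_ki_j}\xi_j(u)\bigr)$.

Let $\cP$ be the space of paths on $[0,\infty)$ for which $\pi(t)/t$ converges to a point of $\cA$, with the metric $\sup_t|\pi(t)-\pi'(t)|/(1+t)$. The maps $P_i:\cP\to\cP$ and the functions $\vep_i(\pi):=-\min\pi^i$ and $\xi_k(t)$ $(t\le\infty)$ are continuous on $\cP$. For $e\ge0$ and a continuous $g$ with $g^i(t)\to+\infty$, define
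\[
\Phi_i^e(g)(t):=g(t)-\min\bigl(e,\ \min_{u\ge t}g^i(u)\bigr)\al_i .
\]
Then, for $\pi\in\cP$, we have
\begin{equation}\label{inverse}
\pi=\Phi_i^{\vep_i(\pi)}(P_i\pi).
\end{equation}
Indeed, let $g=P_i\pi=\pi+\xi\al_i$. We have $g^i(u)\ge\xi(t)$ for $u\ge t$. If $\xi(t)<\vep_i(\pi)$, equality holds at the first $u\ge t$ with $\pi^i(u)=-\xi(t)$.

\subsection{Two inequalities}

\begin{pro}\label{mono}
If $\bi\preceq\bj$, then for every path the coefficient of each $\al_i$ in $D_\bj(t)-D_\bi(t)$ is a nondecreasing function of $t$.
\end{pro}

\begin{pro}\label{bound}
For a cyclic sequence and every path, we have
\[
y_k(t)\le C\max_{u\le t}|\pi(u)|\qquad\hbox{for all }k\ge1\hbox{ and }t\ge0 .
\]
\end{pro}

We make two reductions, valid for both propositions.

First, we may assume that the Cartan matrix is symmetric. By \cite[14.1.5]{Lu} there is a symmetric affine matrix $(\dot a_{pq})$ with an automorphism whose set of orbits is $I$, such that distinct vertices of an orbit are not adjacent and $\sum_{q\in i}\dot a_{pq}=a_{ji}$ for $p\in j$. Define $\dot\pi$ by $\dot\pi^p:=\pi^j$ for $p\in j$. Its level is a constant multiple of $t$. The transform $P_i$ corresponds to $\prod_{q\in i}P_q$, and each factor has the same functions $\xi$ and $y$ as $P_i$. Replacing letters by orbits preserves subwords and cyclic sequences.

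Second, both statements are closed under uniform limits, and they are invariant under the scaling $\pi(t)\mapsto c\pi(t/c)$. So we may assume that $\pi$ is polygonal, that its increments are integral weights, and that the times considered are break points. An integral weight of positive level is conjugate to a dominant one. Hence, by (B2), the piece of $\pi$ between two break points is an element of a crystal isomorphic to some $B(\mu)$.

\begin{proof}[Proof of Proposition \ref{mono}]
Let $0<s<t$, and let $b_1$ and $b_2$ be the pieces of $\pi$ on $[0,s]$ and $[s,t]$. With the modules of Proposition \ref{nak}, we have
\[
D_\bj(t)-D_\bi(t)=\udim J_\bi M/J_\bj M,\qquad D_\bj(s)-D_\bi(s)=\udim J_\bi M_1/J_\bj M_1 .
\]
The first module surjects onto the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bound}]
Let $\bc=(i_1,\dots,i_r)$. Grade $\Pi$ by giving degree $0$ to an arrow from an earlier to a later letter of $\bc$, and degree $1$ to the opposite arrow. The graded pieces are finite-dimensional. By its definition, $J_\bi$ is spanned by the paths of the double quiver whose sequence of vertices is not a subword of $\bi$. Hence $J_{\bc^n}=\Pi_{\ge n}$.

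The center of $\Pi$ is a graded two-dimensional domain. Take a nonzero homogeneous central element $z$ of degree $q>0$. After replacing $z$ by a power, $\tau:=(s_{i_1}\cdots s_{i_r})^q$ is a translation $t_\gamma$. The module $\Pi/z\Pi$ is finite over a graded ring of dimension one, so its graded pieces have bounded dimension.

Let $M$ be the module attached to $\pi|_{[0,t]}$ by Proposition \ref{nak}, and put
\[
d_n:=\hgt\bigl(D_{\bc^{n+1}}(t)-D_{\bc^n}(t)\bigr)=\dim\Pi_{\ge n}M/\Pi_{\ge n+1}M .
\]
The associated graded module $\operatorname{gr}M$ is generated by $d_0$ elements of degree $0$. So the cokernel of $z:\operatorname{gr}_nM\to\operatorname{gr}_{n+q}M$ has dimension at most $Cd_0$, that is,
\begin{equation}\label{growth}
d_{n+q}-d_n\le Cd_0 .
\end{equation}

Lift $\pi(t)$ to $x_0\in\frt^*$ and put $x_k:=x_0+\sum_{j\le k}\xi_j(t)\al_{i_j}$. Writing $y_k=y_k(t)$, we have
\[
x_k=s_{i_k}x_{k-1}+y_k\al_{i_k},\qquad x_{k-1}=s_{i_k}x_k+y_k\al_{i_k}.
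\]
Let $p:=qr$ and let $n$ be a positive multiple of $p$. Iterating these relations, we get
\[
x_{n-p}=\tau x_n+\sum_{n-p<k\le n}y_k\beta_k,\qquad
x_{n+p}=\tau^{-1}x_n+\sum_{n<k\le n+p}y_k\beta_k .
\]
Here the $\beta_k$ are positive roots, because the word $\bc^q$ is reduced \cite{S}. By (\ref{transl}), $(\tau+\tau^{-1}-2)x_n=-t\|\gamma\|^2\delta$. Therefore
\[
\sum_{n-p<k\le n+p}y_k\beta_k=x_{n+p}-2x_n+x_{n-p}+t\|\gamma\|^2\delta .
\]
By (\ref{growth}), the height of the right hand side is at most $C(d_0+t)$. Both $d_0=\hgt D_\bc(t)$ and $t$ are at most $C\max_{u\le t}|\pi(u)|$. Since all $y_k\ge0$, the result follows.
\end{proof}

\section{Random elements of crystals}

\subsection{Measures on $B(\mu)$}
Fix $\nu\in\cA$ and a positive integer $m$. Since $(\al_i,\nu)>0$ and the root multiplicities are bounded, the sum of $e^{(\wt b,\nu)/m}$ over $B(\infty)$ converges, and so does the sum of $\hgt(-\wt b)e^{(\wt b,\nu)/m}$. Let $p_\infty$ be the probability measure on $B(\infty)$ proportional to $e^{(\wt b,\nu)/m}$, and let $p_\mu$ be $p_\infty$ conditioned on $B(\mu)$. For $b\in B(\mu)$ let $l_i(b):=\vep_i(b)+\varphi_i^\mu(b)$ be the length of its $i$-string.

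\begin{lem}\label{gauss}
Let $\mu$ have level $L$ with $1\le L\le m$, and let $b$ have law $p_\mu$.
\begin{enumerate}
\item The law of $(\mu+\wt b-L\nu)/\sqrt{Lm}\in V_0$ is a mixture of laws proportional to $e^{-\|v\|^2/2}$ on cosets of the lattice $\sqrt{L/m}\,\mathsf M$.
\item $p_\mu(l_i\ge R)\le Ce^{-\kappa R^2/(Lm)}$ for all $R\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Lift $\nu$ to $\frt^*$. For a weight $\lambda$ of level $L$,
\[
2L(\lambda,\nu)=(\lambda,\lambda)+L^2(\nu,\nu)-\|\lambda-L\nu\|^2 .
\]
The multiplicity of $\lambda$ and the number $(\lambda,\lambda)$ are constant on each orbit of the translations. By (\ref{transl}), such an orbit maps bijectively onto a coset of $L\mathsf M$ in $V$. Conditioning on the orbit gives (i).

(ii) Along an $i$-string of length $l$ the probabilities decrease from the top, and at least a quarter of the elements, counted from the top, satisfy $(\mu+\wt b)^i\ge l/2$. Hence
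\[
p_\mu(l_i\ge R)\le4\,p_\mu\bigl((\mu+\wt b)^i\ge R/2\bigr).
\]
The laws in (i) have uniformly Gaussian tails since $L/m\le1$. Also $L|\nu|\le C\sqrt{Lm}$. This gives (ii).
\end{proof}

\subsection{The random walk}
Let $\omega_1,\omega_2,\dots$ be independent paths in $B(\Lambda_0)$ with law $p_{\Lambda_0}$, and let $\eta$ be their concatenation, regarded as a path in $V$. By Lemma \ref{gauss}(i) and Poisson summation, $\omega_1(1)$ has mean $\nu_m=\nu+O(e^{-\kappa m})$ and covariance $m({\rm Id}+o(1))$. We take $m$ so large that $\nu_m\in\cA$.

Let $\hat\eta|_{[0,N]}$ be the dominant path in the component of $\eta|_{[0,N]}$. It is obtained by applying a long enough initial part of any admissible sequence of transforms. So these paths are restrictions of a single path $\hat\eta$. Let $b(N)\in B(\hat\eta(N))\subset B(\infty)$ be the element corresponding to $\eta|_{[0,N]}$.

\begin{lem}[cf.\ \cite{LLP}, \cite{BD}]\label{rsk}
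\begin{enumerate}
\item Almost surely $b(N)$ is equal to a fixed element $b$ for all large $N$. This $b$ has law $p_\infty$ and is independent of $\hat\eta$.
\item $\vep_i(\eta)$ is geometric with ratio $e^{-(\al_i,\nu)/m}$ and is independent of $(P_i\eta,\hat\eta)$.
\end{enumerate}
\end{lem}
\begin{proof}
The probability of $(\omega_1,\dots,\omega_N)$ depends only on its total weight. Hence, given $\hat\eta|_{[0,N]}$, the law of $b(N)$ is $p_{\hat\eta(N)}$. In particular the expectation of $\hgt(-\wt b(N))$ is bounded in $N$. For an admissible sequence this height is $\sum_k\xi_k(N)$. The integers $\xi_k(N)$ are nondecreasing in $N$ and determine $b(N)$, so $b(N)$ stabilizes.

By the law of large numbers, every coordinate of $\hat\eta(N)=\eta(N)-\wt b(N)$ tends to $+\infty$. Thus $p_{\hat\eta(N)}\to p_\infty$, which proves (i).

The path $P_i\eta|_{[0,N]}$ determines $\hat\eta|_{[0,N]}$. Given this path, $\vep_i(\eta|_{[0,N]})$ is geometric with the stated ratio, truncated at $(P_i\eta)^i(N)$. Letting $N\to\infty$ gives (ii).
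\end{proof}

\begin{lem}\label{frozen}
Let $u_0\ge0$, and suppose that $\eta^i(u)>\vep_i^*(b)+(\wt b)^i$ for all $u\ge u_0$ and all $i$. Then $\hat\eta-\eta$ and all the functions $D_\bi$ of $\eta$ are constant on $[u_0,\infty)$.
\end{lem}
\begin{proof}
Fix $\bi=(i_1,\dots,i_n)$ and $N>u_0$ with $b(N)=b$. Put $b_k:=\tilde e_{i_k}^{\max}\cdots\tilde e_{i_1}^{\max}b$. By (B1), all $b_k$ lie in $B(\mu)$ for $\mu=\sum_i\vep_i^*(b)\Lambda_i$. So (\ref{phi}) gives, for $i=i_k$,
\[
y_k(N)-\eta^i(N)=(\wt b_{k-1}-\wt b)^i+\vep_i(b_{k-1})\ge-\vep_i^*(b)-(\wt b)^i .
\]
Let $u_1\in[u_0,N]$ be minimal such that $\xi_1,\dots,\xi_n$ are constant on $[u_1,N]$. Then $y_k-\eta^{i_k}$ is constant on this interval, and the hypothesis gives $y_k(u_1)>0$ for all $k\le n$. Hence all $\xi_k$ are constant near $u_1$, which forces $u_1=u_0$. Finally, $\hat\eta=P_\bi\eta$ on $[0,N]$ for a suitable $\bi$.
\end{proof}

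Define the rescaled paths $\pi_{[m]}(t):=\eta(mt)/m$ and $\zeta_{[m]}(t):=\hat\eta(mt)/m$.

\begin{pro}\label{key}
Let $0<\epsilon\le1/h^\vee$ with $m\epsilon\in\mathbb Z$, and let $s,\theta>0$. Condition on the event that $\vep_i(\pi_{[m]})\le\epsilon$ for all $i$. Then the following holds outside an event of probability at most $Ce^{-\kappa\theta^2/\epsilon}$. If $\pi_{[m]}^i(t)>\theta$ for all $t\ge s$ and all $i$, then $\zeta_{[m]}-\pi_{[m]}$ and all the functions $D_\bi$ of $\pi_{[m]}$ are constant on $[s,\infty)$.
\end{pro}
\begin{proof}
Put $\mu:=m\epsilon\rho$, of level $L=m\epsilon h^\vee\le m$. Since $\vep_i(\eta)=\vep_i(b)=\vep_i^*(b^*)$, the conditioning event is $\{b^*\in B(\mu)\}$. The involution $*$ preserves $p_\infty$, so the conditional law of $b^*$ is $p_\mu$. We have
\[
\vep_i^*(b)+(\wt b)^i=\varphi_i^\mu(b^*)-\mu^i\le l_i(b^*).
\]
By Lemma \ref{gauss}(ii), all $l_i(b^*)$ are less than $m\theta$ outside an event of the stated probability. Now apply Lemma \ref{frozen} with $u_0=ms$.
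\end{proof}

\section{Brownian paths}

\subsection{The scaling limit}
Let $\cB$ be a standard Brownian motion in $V_0$. The {\it space-time Brownian motion} with drift $\nu$ is the path
\[
\pi(t):=t\nu+\cB(t).
\]

\begin{lem}\label{donsker}
$\pi_{[m]}$ converges in law to $\pi$ in $\cP$.
\end{lem}
\begin{proof}
We have $\omega_j^i(u)\ge-\vep_i(\omega_j)$ and $\sum_ia_i^\vee\omega_j^i(u)=u\le1$. So $\max_u|\omega_j(u)|\le C(1+\sum_il_i(\omega_j))$, and by Lemma \ref{gauss}(ii) this maximum has fourth moment $O(m^2)$. Donsker's theorem for triangular arrays therefore gives the convergence on bounded intervals. The same moment bound and Kolmogorov's inequality on dyadic intervals show that, for fixed $\theta>0$,
\[
\PP\Bigl(\sup_{t\ge T}|\pi_{[m]}(t)-t\nu_m|/t>\theta\Bigr)=O(1/T)
\]
uniformly in $m$. This controls the large times.
\end{proof}

The point $\zeta_{[m]}(t)$ lies in the compact set $t\bar\cA$. So we can choose a subsequence of the factorials $m$ along which $\bigl(\pi_{[m]},(\zeta_{[m]}(t))_{t\in\Q_{>0}}\bigr)$ converges in law to a pair $(\pi,\zeta)$. We work with this pair from now on. For rational $\epsilon,s>0$ and for $\theta>0$, define the events
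\begin{align*}
E_\epsilon&:=\{\vep_i(\pi)<\epsilon\ \forall i\}=\{\epsilon\rho+\pi\hbox{ stays in }\cC\},\\
H_{s,\theta}&:=\{\min_{t\ge s}\pi^i(t)>\theta\ \forall i\},\\
G_s&:=\{\zeta-\pi\hbox{ and all }D_\bi\hbox{ are constant on }[s,\infty)\cap\Q\}.
\end{align*}

\begin{pro}\label{limit}
\begin{enumerate}
\item For any sequence, $\zeta$ is independent of $(\xi_k(\infty))_{k\ge1}$.
\item $\vep_i(\pi)$ is exponential with rate $(\al_i,\nu)$ and is independent of $(P_i\pi,\zeta)$.
\item $\PP\bigl((E_\epsilon\cap H_{s,\theta})\setminus G_s\bigr)\le Ce^{-\kappa\theta^2/\epsilon}\,\PP(E_\epsilon)$ for $\epsilon\le1/h^\vee$.
\end{enumerate}
\end{pro}
\begin{proof}
For $\pi_{[m]}$, the numbers $\xi_k(\infty)$ are functions of $b$. So (i) and (ii) follow from Lemma \ref{rsk} by continuity. The event on the left of (iii) is open, and by (ii) the boundary of $E_\epsilon$ is negligible. Hence (iii) follows from Proposition \ref{key}.
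\end{proof}

\subsection{Invariants are independent of $E_\epsilon$}

\begin{lem}\label{indep}
Let $F$ be an event which, for every $i\in I$, is measurable with respect to $(P_i\pi,\zeta)$. Then $\PP(F\cap E_\epsilon)=\PP(F)\PP(E_\epsilon)$. Moreover $\PP(E_\epsilon)>0$.
\end{lem}
\begin{proof}
Put $\lambda:=\epsilon\rho$ and $\chi_w:=\det(w)e^{(w\lambda-\lambda,\nu)}$ for $w\in W$. The series $\sum_w\chi_w$ converges absolutely, and its sum is positive by the denominator formula.

The curve $w\lambda+\pi(t)$ lies in $\cC$ for large $t$. If it is not always in $\cC$, it is on a wall at the last time when it is outside $\cC$. Fix an order on $I$, and let $E_{w,i}$ be the event that $i$ is the first index whose coordinate vanishes at this time. For $w\ne1$, the events $E_{w,i}$ $(i\in I)$ partition the whole space. For $w=1$, they partition the complement of $E_\epsilon$. Thus
\begin{equation}\label{sum}
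\PP(F)\sum_w\chi_w=\PP(F\cap E_\epsilon)+\sum_i\sum_w\chi_w\PP(F\cap E_{w,i}).
\end{equation}

We show that the terms $(w,i)$ and $(s_iw,i)$ cancel. We may assume that $c:=(w\lambda)^i>0$. By (\ref{inverse}), $\pi=\Phi_i^e(g)$ with $g=P_i\pi$ and $e=\vep_i(\pi)$. On $E_{w,i}$ we have $e\ge c$. For $e\ge c$, compare the two curves
\[
w\lambda+\Phi_i^e(g)\qquad\hbox{and}\qquad s_iw\lambda+\Phi_i^{e-c}(g).
\]
Let $t_0$ be the last time at which $g^i=e$. On $[t_0,\infty)$ both curves are equal to $w\lambda+g-e\al_i$. At $t_0$ their $i$-th coordinate is $c-e\le0$, so they are outside $\cC$. Hence $\Phi_i^e(g)\in E_{w,i}$ if and only if $e\ge c$ and $\Phi_i^{e-c}(g)\in E_{s_iw,i}$.

Now fix $(g,\zeta)$, which determines whether $F$ occurs, and integrate over $e$ using Proposition \ref{limit}(ii). We obtain
\[
\PP(F\cap E_{w,i})=e^{-c(\al_i,\nu)}\PP(F\cap E_{s_iw,i}).
\]
Since $\chi_{s_iw}=-e^{-c(\al_i,\nu)}\chi_w$, the double sum in (\ref{sum}) vanishes. Taking for $F$ the whole space gives $\PP(E_\epsilon)=\sum_w\chi_w$, and the lemma follows.
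\end{proof}

\subsection{Brownian motion in the alcove}
Let $\mathsf k_u(x,x')$ be the heat kernel of $\frac12\Delta$ on $\cA$ with Dirichlet boundary condition. Let $\lambda_1$ be its first eigenvalue and $\phi>0$ the normalized first eigenfunction. The {\it Brownian motion conditioned to stay in the alcove} is the Markov process $X$ in $\cA$ with transition density
\[
e^{\lambda_1u}\,\mathsf k_u(x,x')\,\phi(x')/\phi(x).
\]
It has continuous paths and never reaches the boundary. We start it at $X(0)=\nu$.

\begin{lem}\label{cond}
Let $\epsilon\to0$. Under $\PP(\,\cdot\,|E_\epsilon)$, the finite-dimensional laws of $(\pi(t))_{t>0}$ converge to those of $(tX(1/t))_{t>0}$. Moreover $\PP(G_s|E_\epsilon)\to1$ for each $s$.
\end{lem}
\begin{proof}
Put $\ell:=\epsilon h^\vee$ and $a:=\rho/h^\vee\in\cA$. For $0<u\le1/\ell$ set
\[
Y(u):=u\bigl(\epsilon\rho+\pi(1/u-\ell)\bigr)=(1-u\ell)\nu+u\ell a+u\cB(1/u-\ell).
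\]
Computing the covariance, we see that $Y$ is a Brownian bridge in $V_1$ from $\nu$ to $a$, of duration $1/\ell$. The event $E_\epsilon$ says that $Y$ stays in $\cA$. So, given $E_\epsilon$, the law of $Y|_{[0,U]}$ has density
\[
\mathsf k_{1/\ell-U}(Y(U),a)\big/\mathsf k_{1/\ell}(\nu,a)
\]
with respect to the Brownian motion from $\nu$ killed at $\partial\cA$. By the eigenfunction expansion, this density converges uniformly to $e^{\lambda_1U}\phi(Y(U))/\phi(\nu)$. Hence $Y|_{[0,U]}\to X|_{[0,U]}$ in total variation. Since $\pi(t)=(t+\ell)Y(1/(t+\ell))-\epsilon\rho$, the first assertion follows.

For $t\ge s$ we have $\pi^i(t)\ge s\min_{u\le1/s}Y^i(u)-\epsilon$. As $X$ does not reach $\partial\cA$, we get
\[
\lim_{\theta\to0}\ \liminf_{\epsilon\to0}\ \PP(H_{s,\theta}|E_\epsilon)=1 .
\]
Together with Proposition \ref{limit}(iii), this proves the second assertion.
\end{proof}

\section{Pitman's theorem in affine type}

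\begin{df}
Let $\pi\in\cP$ and $s>0$. A word $\bi$ is {\it $s$-stable} for $\pi$ if $D_\bj-D_\bi$ is constant on $[s,\infty)$ for every $\bj\succeq\bi$. In that case we put
\[
\Delta_\pi(s,t):=P_\bi\pi(t)-P_\bi\pi(s)\qquad(t\ge s).
\]
\end{df}
This does not depend on the $s$-stable word, since two words are subwords of a common one.

\begin{lem}\label{inv}
A path $\pi$ has an $s$-stable word if and only if $P_i\pi$ has one, and then $\Delta_\pi(s,t)=\Delta_{P_i\pi}(s,t)$.
\end{lem}
\begin{proof}
Write $i\bj$ for the word $\bj$ preceded by $i$. A word $\bi$ is $s$-stable for $P_i\pi$ if and only if the function $D_{i\bj}-D_{i\bi}$ of $\pi$ is constant on $[s,\infty)$ for every $\bj\succeq\bi$.

If $\bi$ is $s$-stable for $\pi$, this condition holds, because $i\bj$ and $i\bi$ both contain $\bi$. Also $P_\bi P_i\pi=P_{i\bi}\pi$ has the same increments as $P_\bi\pi$ on $[s,\infty)$.

Conversely, let $\bi$ be $s$-stable for $P_i\pi$ and let $\bj\succeq i\bi$. Then $i\bi\preceq\bj\preceq i\bj$. By Proposition \ref{mono}, both $D_{i\bj}-D_\bj$ and $D_\bj-D_{i\bi}$ are nondecreasing. Their sum is constant on $[s,\infty)$, so each of them is. Thus $i\bi$ is $s$-stable for $\pi$.
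\end{proof}

We now come to the main result.

\begin{thm}\label{main}
Let $\frg$ be any affine Lie algebra, let $\nu\in\cA$, and let $\pi$ be the space-time Brownian motion with drift $\nu$. There is a continuous process $Z$ with $Z(0)=0$, adapted to $\pi$, with the following properties.
\begin{enumerate}
\item Almost surely, for every admissible sequence and every $s>0$, there is $n_0$ such that
\[
\pi_n(t)-\pi_n(s)=Z(t)-Z(s)\qquad\hbox{for all }t\ge s\hbox{ and }n\ge n_0 .
\]
\item The process $(uZ(1/u))_{u>0}$ is the Brownian motion started at $\nu$ and conditioned to stay in the alcove.
\item For a cyclic sequence, almost surely
\[
\lim_{k\to\infty}\ \sup_{t\ge0}\ \Bigl|\pi_{k-1}^{i_k}(t)-\min_{u\le t}\pi_{k-1}^{i_k}(u)-Z^{i_k}(t)\Bigr|=0 .
\]
\item $Z$ is independent of the string coordinates $\xi_k:=\xi_k(\infty)$ $(k\ge1)$. For a cyclic sequence, almost surely the limits
\[
\wt(\xi)^i:=-\lim_{k\to\infty,\ i_k=i}\Bigl(\xi_k+\sum_{j<k}a_{ii_j}\xi_j\Bigr)\qquad(i\in I)
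\]
exist and define a point $\wt(\xi)\in V_0$, and for all $t>0$
\[
\pi(t)=\lim_{n\to\infty}\Phi_{i_1}^{\xi_1}\cdots\Phi_{i_n}^{\xi_n}\Bigl(Z+\wt(\xi)+\sum_{k\le n}\xi_k\al_{i_k}\Bigr)(t).
\]
\end{enumerate}
\end{thm}
\begin{proof}
(i) For rational $s>0$, let $F_s$ be the event that $\pi$ has an $s$-stable word and that $\Delta_\pi(s,t)=\zeta(t)-\zeta(s)$ for all rational $t\ge s$. By Lemma \ref{inv}, $F_s$ is measurable with respect to $(P_i\pi,\zeta)$ for every $i$. On $G_s$ the empty word is $s$-stable, so $G_s\subset F_s$. By Lemmas \ref{indep} and \ref{cond},
\[
\PP(F_s)=\PP(F_s|E_\epsilon)\ge\PP(G_s|E_\epsilon)\longrightarrow1\qquad(\epsilon\to0).
\]
Thus all the events $F_s$ hold almost surely. Since $\Delta_\pi(s,\cdot)$ is continuous and $\zeta(s)\in s\bar\cA$, the family $\zeta$ extends to a continuous path $Z$ with $Z(0)=0$. Every long enough initial part of an admissible sequence contains a given $s$-stable word, which proves (i). In particular
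\begin{equation}\label{Z}
Z(t)=\lim_{s\to0}\ \lim_{n\to\infty}\bigl(\pi_n(t)-\pi_n(s)\bigr),
\end{equation}
so $Z$ is adapted to $\pi$.

(ii) Take rational numbers $s<t_1<\dots<t_r$. By Lemma \ref{indep}, the law of $(Z(t_j)-Z(s))_j$ is the same under $\PP$ and under $\PP(\,\cdot\,|E_\epsilon)$. On $G_s$ this vector equals $(\pi(t_j)-\pi(s))_j$. By Lemma \ref{cond}, its law is therefore that of $(t_jX(1/t_j)-sX(1/s))_j$. Now let $s\to0$.

(iii) Fix $s>0$. By (i), for large $k$ the function $\xi_k(\cdot)$ is constant on $[s,\infty)$, and so is $y_k-Z^{i_k}$. Hence, by Proposition \ref{bound},
\[
\limsup_{k\to\infty}\ \sup_{t\ge0}|y_k(t)-Z^{i_k}(t)|\le C\max_{u\le s}|\pi(u)|+\max_{u\le s}|Z(u)| .
\]
The right hand side tends to $0$ with $s$.

(iv) The independence is Proposition \ref{limit}(i). By (i), $\pi_n-Z$ is constant on $[s,\infty)$ for large $n$. So $c_0:=\lim_{t\to\infty}(\pi(t)-Z(t))\in V_0$ exists, and
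\begin{equation}\label{offset}
\pi_n=Z+c_0+\sum_{k\le n}\xi_k\al_{i_k}\qquad\hbox{on }[s,\infty)\hbox{ for large }n .
\end{equation}
For $i_k=i$, the limit of $y_k(t)-Z^i(t)$ as $t\to\infty$ is $c_0^i+\xi_k+\sum_{j<k}a_{ii_j}\xi_j$. By (iii) this tends to $0$ with $k$, so $\wt(\xi)$ exists and equals $c_0$. By (\ref{inverse}) we have $\pi=\Phi_{i_1}^{\xi_1}\cdots\Phi_{i_n}^{\xi_n}(\pi_n)$. The value of $\Phi_i^e(g)$ at time $t$ depends only on $g|_{[t,\infty)}$. So (\ref{offset}) gives the last formula, in which the sequence is in fact eventually constant.
\end{proof}

{\sl Remark.} For $A_1^{(1)}$, a point of $V_t$ is determined by one coordinate, and (ii) and (iii) give the theorem of \cite{BD}. If $\xi$ had finite support, $\wt(\xi)$ would be the usual weight $-\sum_k\xi_k\al_{i_k}$. So (iv) shows that the weight function on the ultra-discretized Schubert cells has a renormalized extension to their limit, almost everywhere.

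\section{Compact groups and Frenkel's formula}

On a bounded time interval, the laws of $\pi$ for different drifts $\nu\in V_1$ are equivalent by the Cameron-Martin formula. Hence (\ref{Z}) defines $Z$ almost surely for every $\nu\in V_1$, and (i) and (iii) of Theorem \ref{main} remain true on bounded intervals.

The first application gives the conditional law of the weight $\pi(t)$ when the highest weight $Z(t)$ is known. In finite type this is a Duistermaat-Heckman measure \cite{BBO}. In untwisted affine type, the ratio below is the one in Frenkel's orbit character formula (\cite{F}, \cite{D2}).

\begin{cor}
Let $\pi$ have drift $\nu\in\cA$. For $\nu'\in\cA$ and $t>0$, we have
\[
\mathbb E\Bigl[e^{(\nu'-\nu,\cB(t))-\frac t2\|\nu'-\nu\|^2}\Bigm|Z(u),\,u\le t\Bigr]
=\frac{\mathsf k_{1/t}(\nu',Z(t)/t)\,/\,\phi(\nu')}{\mathsf k_{1/t}(\nu,Z(t)/t)\,/\,\phi(\nu)} .
\]
\end{cor}
\begin{proof}
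By the Cameron-Martin formula, the left hand side is the density of the law of $Z|_{[0,t]}$ for the drift $\nu'$ with respect to its law for the drift $\nu$. By Theorem \ref{main}(ii), these are the laws of $X|_{[1/t,\infty)}$ started at $\nu'$ and at $\nu$. The two processes have the same transition density. So the density in question is the ratio of the densities of $X(1/t)$, which is the right hand side.
\end{proof}

Let $G_c$ be a simply connected compact simple Lie group, and let $\frg$ be the corresponding untwisted affine algebra. The conjugacy classes of $G_c$ are parametrized by $\bar\cA$, and the identity corresponds to $\Lambda_0$. Scale the invariant metric so that this parametrization is isometric. By the classical formula for the radial part of the Laplacian (see \cite{F}), the conjugacy class of a Brownian motion on $G_c$ started in a class $\nu\in\cA$ is the process $X$.

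\begin{cor}\label{compact}
Let $\pi(t)=t\Lambda_0+\cB(t)$. Then $(uZ(1/u))_{u>0}$ has the law of the conjugacy class of the Brownian motion on $G_c$ started at the identity.
\end{cor}
\begin{proof}
Let $\nu\in\cA$ tend to $\Lambda_0$ in Theorem \ref{main}(ii). The law of $\pi|_{[0,T]}$, and hence that of $Z|_{[0,T]}$, converges in total variation. The law of the Brownian motion on $G_c$ depends continuously on its starting point.
\end{proof}

\begin{ex}\rm
Let $G_c=SU(n)$. Identify $V_t$ with $\{x\in\R^n\,|\,\sum x_j=0\}$, so that
\[
x^i=x_i-x_{i+1}\quad(1\le i<n),\qquad x^0=t+x_n-x_1 .
\]
Start from a standard Brownian motion in this hyperplane, and apply $P_0,P_1,\dots,P_{n-1}$ repeatedly in this order. By Theorem \ref{main}(iii) and Corollary \ref{compact}, the limits
\[
2\pi u\lim_{k\to\infty,\ i_k=i}y_k(1/u)\qquad(i=0,\dots,n-1)
\]
exist almost surely. Jointly in $u>0$, they are distributed as the $n$ angles between consecutive eigenvalues of the Brownian motion on $SU(n)$ at time $u$.
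\end{ex}

\end{document}
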